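# Multiple Eisenstein series, the motivic Lie algebra and cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the algebra of multiple Eisenstein series is the tensor product of the quasimodular forms with the dual enveloping algebra of a Lie algebra $\mathfrak g$. This Lie algebra is generated by the motivic elements $\sigma_3,\sigma_5,\dots$ and their iterates under a raising operator. Every cuspidal Hecke eigenform gives two relations in $\mathfrak g$. We deduce an upper bound for the dimensions that differs from Okounkov's conjecture by one term $x^{24}$ in the denominator. We also deduce Brown's conjecture that his exceptional depth-four elements are motivic.

## 1. Introduction

For $k_1,\dots,k_r\ge2$, the multiple Eisenstein series of Gangl, Kaneko and Zagier [GKZ] is
$$G_{k_1,\dots,k_r}(\tau)=\sum_{v_1\succ\dots\succ v_r\succ0}v_1^{-k_1}\cdots v_r^{-k_r}.$$
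Here $\mathbb Z\tau+\mathbb Z$ is ordered lexicographically, and Eisenstein summation is used. Let $\mathcal E$ be the $\mathbb Q$-algebra spanned by $1$ and these series.

### Previous results

**Structure.** Bachmann and Kanno [BKan] proved that $\mathcal E$ is an $\mathfrak{sl}_2$-algebra, isomorphic to the associated graded of Okounkov's algebra of multiple $q$-zeta values. For the algebra of *formal* multiple Eisenstein series, Bachmann and Burmester [BB] proved the decomposition $\mathbb Q[G_2,G_4,G_6]\otimes U(\mathfrak B)^\vee$, where $\mathfrak B$ is the uri Lie algebra of [BKaw]. They expect, but leave open, a Hopf algebra structure on $\mathcal E/(G_2,G_4,G_6)$ and a coaction on $\mathcal E$.

**Generators and relations.** Bachmann [Ba] constructed an $\mathfrak{sl}_2$-action on $\mathfrak B$. Conjecturally, $\mathfrak B$ is generated by elements $\xi_1,\xi_3,\xi_5,\dots$ and their iterates under the raising operator, with two relations for each cusp form. He found the two relations of weight 12 by computer and left general weight open.

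**Dimensions.** Okounkov's conjecture [Ok] (see also [BKü]) says that $\sum_k\dim\mathcal E_k\,x^k=1/\Omega(x)$, where
$$\Omega(x)=1-x^2-x^3-x^4-x^5+x^8+x^9+x^{10}+x^{11}+x^{12}.$$
The best general upper bound I know is due to Kina [Ki] and rests on a transformation law of Yu [Yu]. For $\mathcal E$ it reads $(1-x^{12})/(\Omega(x)-2x^{12})$. It exceeds the conjecture already in weight 12.

**Multiple zeta values.** Let $p(X,Y)$ be a restricted even period polynomial. This means that $p$ is homogeneous, antisymmetric and even in each variable, that $p(X,0)=0$, and that $p(u,v)+p(v,w)+p(w,u)=0$ whenever $u+v+w=0$. Put $p_1=p/XY$ and $p_0=p_1/(X-Y)$. Brown [Br3] showed that
$$\mathbf e_p=\sum_{\mathbb Z/5}\Big(p_1(y_4-y_3,\,y_2-y_1)+(y_0-y_1)\,p_0(y_2-y_3,\,y_4-y_3)\Big)$$
solves the linearized double shuffle equations. The sum is over cyclic shifts of the indices, and $y_0^{n_0}\cdots y_r^{n_r}$ stands for the word $e_0^{n_0}e_1\cdots e_1e_0^{n_r}$. As part of his motivic Broadhurst–Kreimer conjecture, he conjectured that every $\mathbf e_p$ lies in the depth-graded motivic Lie algebra. This had been checked in low weights.

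### New results

Let $\mathfrak g^{\mathfrak m}\subset\mathbb Q\langle e_0,e_1\rangle$ be the motivic Lie algebra, with the Ihara bracket $\{\,,\}$. Weight is the total degree and depth is the degree in $e_1$. By [DG], $\mathfrak g^{\mathfrak m}$ is generated by elements
$$\sigma_a=\operatorname{ad}(e_0)^{a-1}e_1+(\text{higher depth}),\qquad a\ge3\text{ odd}.$$

Put $z_k=e_0^{k-1}e_1$ and $F=\mathbb Q\langle z_1,z_2,\dots\rangle/(z_1)=\mathbb Q\langle z_2,z_3,\dots\rangle$. For $\psi\in\mathbb Q\langle e_0,e_1\rangle$, obtain $\psi_*\in F$ by deleting the words that end in $e_0$ and setting $z_1=0$. For $\psi\in\mathfrak g^{\mathfrak m}$, the derivation $\rho_\psi\colon e_0\mapsto[\psi,e_0],\ e_1\mapsto0$ induces a derivation of $F$. Define operators on $F$ by
$$s_\psi(y)=\rho_\psi(y)+y\psi_*,\qquad t(y)=z_2y .$$
The first is the Ihara action, so $[s_\psi,s_\phi]=s_{\{\psi,\phi\}}$. Put
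$$s_a=s_{\sigma_a},\qquad s_a^{(m)}=(-\tfrac12\operatorname{ad}t)^m s_a .$$
Let $\mathfrak g\subset\operatorname{End}F$ be the Lie algebra generated by all $s_a^{(m)}$, and let $\mathfrak h=\mathbb Qt\oplus\mathfrak g$.

**Theorem A.** *The transposes of the operators in $\mathfrak h$ induce derivations of $\mathcal E$, with invariants $\mathcal E^{\mathfrak h}=\mathbb Q[G_4,G_6]$ and $\mathcal E^{\mathfrak g}=\mathbb Q[G_2,G_4,G_6]$. There is an isomorphism of graded algebras*
$$\mathcal E\cong\mathbb Q[G_2,G_4,G_6]\otimes U(\mathfrak g)^\vee .$$
*The quotient $\mathcal E/(G_2,G_4,G_6)$ is canonically the Hopf algebra $U(\mathfrak g)^\vee$, and it coacts on $\mathcal E$. In particular, $\mathcal E$ is a polynomial algebra.*

Thus the analogue for $\mathcal E$ of the generation conjecture [Ba, Conjecture F] is true. Following [Ba], define Rankin–Cohen brackets
$$[s_a,s_b]_n=\sum_{i+j=n}(-1)^i\binom{n+a-1}{j}\binom{n+b-1}{i}[s_a^{(i)},s_b^{(j)}].$$
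For $f\in S_k=S_k(\mathrm{SL}_2(\mathbb Z))$, put $\Lambda(f,s)=(2\pi)^{-s}\Gamma(s)L(f,s)$.

**Theorem B.** *For each normalized Hecke eigenform $f\in S_k$ and each $\varepsilon\in\{0,1\}$, there is a relation in $\mathfrak g\otimes\mathbb C$ of the form*
$$\sum_{\substack{a+b+2n=k\\ a,b\ge3\ \mathrm{odd},\ n\equiv\varepsilon\ (2)}}(-1)^{\frac{b-1}2}\binom{k-2}{a+n-1}\Lambda(f,k-1-n)\,\Lambda(f,a+n)\,[s_a,s_b]_n+\mathcal R=0 .$$
*Here $\mathcal R$ is a weight-$k$ combination of brackets of $s_{a_1}^{(m_1)},\dots,s_{a_r}^{(m_r)}$ with $r\ge4$ and $\sum m_i\equiv\varepsilon\pmod 2$.*

In weight 12 these relations are
$$[s_3,s_9]-3[s_5,s_7]+\tfrac{691}{540}[s_3,s_5]_2=0,$$
$$175[s_3,s_3]_3+400[s_3,s_7]_1-336[s_5,s_5]_1=0.$$
They agree with the computed relations of [Ba, Theorem G] on setting $\xi_1=0$.

**Theorem C.** *Coefficientwise,*
$$\sum_k\dim\mathcal E_k\,x^k\ \le\ \frac1{\Omega(x)-x^{24}} .$$

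So Okounkov's numbers are upper bounds for $k\le23$. The exponential growth rate of this bound is about $1.47953$. The conjectured rate is about $1.47948$, and Kina's bound gives about $1.4902$.

**Theorem D.** *All of Brown's elements $\mathbf e_p$ are motivic. More precisely, let $p=\sum p_{ab}X^{a-1}Y^{b-1}$ be the restricted even period polynomial of an eigenform $f\in S_k$. Then $\mathfrak g^{\mathfrak m}\otimes\mathbb C$ contains an element*
$$\psi=\sum p_{ab}\{\sigma_a,\sigma_b\}+(\text{brackets of at least four }\sigma\text{'s})$$
*such that*
$$\psi=\pi^2\,\frac{L(f,k-3)}{L(f,k-1)}\;\mathbf e_p+(\text{depth}\ge5).$$

In weight 12 this gives the known leading term $\frac{691}{144}\mathbf e_{12}$ of $\{\sigma_3,\sigma_9\}-3\{\sigma_5,\sigma_7\}$. To my knowledge, a proportionality involving critical $L$-values was first conjectured by Yasuda (unpublished).

The proofs rest on a wall-crossing formula for rotating the order on the lattice. A full turn gives
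$$\prod_{\gcd(c,d)=1}\exp\Bigg(\sum_{a\ge3\text{ odd}}\ \sum_{m\ge0}\frac{2\zeta(a)\,(-2\pi ic)^m}{m!\,(c\tau+d)^{a+m}}\,s_a^{(m)}\Bigg)=1,\tag{1}$$
where the factors are written from left to right by increasing $\arg(c\tau+d)\in[0,2\pi)$.

**What is not proved.** I do not treat indices $k_i=1$, which correspond to the generator $\xi_1$, or the formal Lie algebra $\mathfrak B$ itself. I do not show that Theorem B gives all relations in $\mathfrak g$. Okounkov's exact formula remains open.

## 2. Crossing one wall

Infinite series are taken in weight completions, with complex coefficients. Let $[c]$ be multiplication by $c^k$ in weight $k$. Put
$$A(v)=1+\sum_{k\ge2}z_kv^{-k}.$$
Let $\Delta$ be the multiplicative coproduct on $F$ for which $A(v)$ is group-like. The graded dual of $(F,\Delta)$ is the harmonic (stuffle) algebra $\mathfrak H$.

For $\mu/\lambda\notin\mathbb R$, put
$$\mathbb G(\mu,\lambda)=\prod_{m\ge1}\Big(\prod_{n\in\mathbb Z}A(m\mu+n\lambda)\Big)\cdot\prod_{n\ge1}A(n\lambda).$$
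In such products, larger indices stand to the left. We have $\mathbb G(\mu,\lambda)=[\lambda^{-1}]\mathbb G(\mu/\lambda,1)$. The map $G\colon w\mapsto\langle w,\mathbb G(\tau,1)\rangle$ is the usual algebra surjection $\mathfrak H\to\mathcal E$.

Let $\Theta$ be the exponential of a Lie series without linear term. The automorphism $\alpha_\Theta\colon e_0\mapsto\Theta e_0\Theta^{-1},\ e_1\mapsto e_1$ acts on $F$. Put $S_\Theta(y)=\alpha_\Theta(y)\Theta_*$. This is an action of the Ihara group, whose law is $\Theta\circ\Theta'=\alpha_\Theta(\Theta')\Theta$. Its derivative is $\psi\mapsto s_\psi$.

We need explicit formulas. Let $\partial$ be the derivation $e_0\mapsto1$, $e_1\mapsto0$. It kills Lie polynomials of weight at least 2, so it commutes with each $\rho_\psi$. It acts on $F$, with $\partial z_2=0$. Let $\dagger$ be the anti-automorphism $z_k\mapsto(-1)^kz_k$. For $\chi=\psi$ or $\Theta$, define $\chi_j$ by $\sum_j\chi_jv^j=e^{-v\partial}\chi_*$. Then, in $F$ and for $k\ge1$,
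$$\alpha_\Theta(z_k)=\sum_{i,j\ge0}(-1)^j\,\Theta_i\,z_{k+i+j}\,\Theta_j^\dagger,\qquad \rho_\psi(z_k)=\sum_{j\ge0}\big(\psi_jz_{k+j}+(-1)^jz_{k+j}\psi_j^\dagger\big).\tag{2}$$
Indeed, before setting $z_1=0$, the equation $\partial\chi=0$ gives $\chi=\sum\chi_je_0^j$. The antipode $\iota$, which is the anti-automorphism $e_i\mapsto-e_i$, therefore satisfies $\iota(\chi)e_1=\sum(-1)^jz_{j+1}\chi_j^\dagger$. Now use $\iota\Theta=\Theta^{-1}$ and $\iota\psi=-\psi$.

Let $\Phi$ be the generating series of shuffle-regularized multiple zeta values, so that $\Phi_*=\prod_{n\ge1}A(n)$. Write $\Phi^-=[-1]\Phi$.

By [DG, §5.20] (see [Br1, §2.3]), we have $\Phi=g\circ\Phi_{\rm ev}$. Here $g$ lies in the group with Lie algebra $\mathfrak g^{\mathfrak m}\otimes\mathbb C$, and $\Phi_{\rm ev}$ has only terms of even weight. Hence the single-valued associator [Br2]
$$\Phi\circ(\Phi^-)^{\circ-1}=g\circ(g^-)^{\circ-1}$$
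lies in the same group. It is inverted by $[-1]$, so its logarithm has only odd weights. Comparing depth-one terms, we may write the logarithm as $\sum_a2\zeta(a)\sigma_a$ for suitable generators $\sigma_a$ of $\mathfrak g^{\mathfrak m}\otimes\mathbb C$.

We use these generators from now on. Any other choice differs by brackets of at least three $\sigma$'s, which does not affect the theorems. Put
$$J_\lambda=\exp\Big(\sum_a2\zeta(a)\lambda^{-a}s_a\Big)=[\lambda^{-1}]\,S_\Phi S_{\Phi^-}^{-1}\,[\lambda].$$

**Lemma 1.** *We have $\mathbb G(\mu,\lambda)=J_\lambda\,\mathbb G(\mu,-\lambda)$. Every element of $\mathfrak h$ is a coderivation of $(F,\Delta)$.*

*Proof.* We first recall the Fourier expansion of [Bo, BT]. Put $T(v)=\prod_{n\in\mathbb Z}A(v+n)$ and $\Psi_k(v)=\sum_{n\in\mathbb Z}(v+n)^{-k}$. Since $e^{-v\partial}A(n)=A(n+v)$ and $A(v)^\dagger=A(-v)$, near $v=0$ we have
$$T(v)=\Big(\sum_i\Phi_iv^i\Big)A(v)\Big(\sum_j(-v)^j\Phi_j^\dagger\Big).$$
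By (2), the coefficient of $v^{-k}$ is $\alpha_\Phi(z_k)$, which is zero for $k=1$. The function $T$ is periodic and tends to $1$ at $\pm i\infty$. Liouville's theorem gives
$$T(v)=\alpha_\Phi(B(v)),\qquad B(v)=1+\sum_{k\ge2}z_k\Psi_k(v).$$
Therefore
$$\mathbb G(\mu,\lambda)=[\lambda^{-1}]S_\Phi[\lambda]\ \prod_{m\ge1}\Big(1+\sum_{k\ge2}z_k\sum_{n\in\mathbb Z}(m\mu+n\lambda)^{-k}\Big).$$
The last product is even in $\lambda$. This proves the first claim.

The functions $1,\Psi_2,\Psi_3,\dots$ are linearly independent and span an algebra. So there is a unique continuous multiplicative coproduct $\Delta'$ for which $B(v)$ is group-like. It commutes with $[-1]$, because $\Psi_k(-v)=(-1)^k\Psi_k(v)$.

Since $T(v)$ and $\Phi_*$ are group-like for $\Delta$, the operator $S_\Phi$ carries $\Delta'$ to $\Delta$. So does $S_{\Phi^-}=[-1]S_\Phi[-1]$. Thus $J_1$ preserves $\Delta$, and the homogeneous components of its logarithm are coderivations. Finally, $t$ is a coderivation because $z_2$ is primitive. ∎

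**Lemma 2.** *(i) The map $\mathfrak h\to F$, $x\mapsto x(1)$, is injective.*

*(ii) The Lie algebra $\mathfrak h$ has an automorphism that fixes every $s_\psi$ and sends $t$ to $-t$.*

*Proof.* Let $L_n$ be left multiplication by $n\in F$. We have $[s_\psi,L_n]=L_{\rho_\psi(n)}$. Hence every homogeneous $x\in\mathfrak h$ has the form $s_\psi+L_n$ with $\psi\in\mathfrak g^{\mathfrak m}$ and $\partial n=0$.

(i) Suppose $x(1)=0$. Then $\psi_*=-n$, so $\psi_j=0$ for $j\ge1$. Now (2) gives $\rho_\psi(z_k)=\psi_*z_k+z_k\psi_*^\dagger$.

By Lemma 1, the element $\psi_*=s_\psi(1)$ is primitive, and so $\rho_\psi$ is a coderivation. Thus
$$\rho_\psi(z_2)-[\psi_*,z_2]=z_2(\psi_*+\psi_*^\dagger)$$
is primitive. The element $\psi_*^\dagger$ is also primitive, and a product of two nonzero primitive elements is never primitive. Hence $\psi_*^\dagger=-\psi_*$. It follows that $s_\psi=L_{\psi_*}$ and $x=0$.

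(ii) Write $x(y)=\rho_x(y)+y\,x(1)$, where $\rho_x=\rho_\psi+\operatorname{ad}n$. The map $x\mapsto\rho_x$ is a Lie homomorphism. For large $k$, formula (2) shows that the part of $\rho_x(z_k)$ ending in $z_k$ is $x(1)z_k$. So $x\mapsto\rho_x$ is injective. Conjugation by $\dagger$ fixes $\rho_\psi$, again by (2), and it negates $\rho_t=\operatorname{ad}z_2$. ∎

## 3. Crossing all walls

Fix $\tau$ in the upper half-plane. For a primitive vector $\lambda=c\tau+d$ of $\mathbb Z\tau+\mathbb Z$, choose a basis $(\mu,\lambda)$ with $\operatorname{Im}(\mu/\lambda)>0$. Let $\lambda^-$ and $\lambda^+$ denote the lexicographic orders of the bases $(\mu,\lambda)$ and $(\mu,-\lambda)$.

Place these two orders on the circle of directions just before and just after $\lambda$, going counterclockwise. For an order $\theta$, the positive vectors are then those in the half-circle following $\theta$. Let $\mathbb G_\theta$ be the corresponding series $\mathbb G(\mu,\pm\lambda)$.

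For $\theta=\lambda^\pm$, the coefficient of $z_2$ in $\mathbb G_\theta$ is
$$\eta_\lambda=G_2(\tau)-\pi ic/\lambda,$$
by the transformation law of $G_2$. Put $\widetilde{\mathbb G}_\theta=e^{-\eta_\lambda t}\,\mathbb G_\theta$.

Call a word admissible if it does not begin with $z_2$. One has $\mathfrak H=\mathfrak H^{\rm adm}[z_2]$ [BKan, §2]. The character $\widetilde{\mathbb G}_\theta$ of $\mathfrak H$ kills $z_2$ and agrees with $\mathbb G_\theta$ on admissible words. So its coefficients are fixed linear combinations of admissible coefficients of $\mathbb G_\theta$.

The next proposition says that $\widetilde{\mathbb G}_\theta$ varies only through its jumps. Yu's transformation law ([Yu], as stated in [Ki, §1]) expresses this property in additive form. We give a direct proof. Work modulo weights greater than a fixed $K$, with any norm. Implied constants depend on $K$ and $\tau$.

**Proposition 3.** *Let $(\lambda,\lambda')$ run over consecutive pairs in the cyclically ordered set of primitive vectors of length at most $Q$. Then*
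$$\sum\big\|\widetilde{\mathbb G}_{\lambda^+}-\widetilde{\mathbb G}_{\lambda'^-}\big\|\longrightarrow0\qquad(Q\to\infty).$$

*Proof.* Put $R=Q^9$. Let $\mathbb G_{\theta,R}$ be the ordered product of $A(v)$ over $v\succ0$ with $|v|\le R$.

*Truncation.* In a chain $v_1\succ\dots\succ v_r\succ0$, all points lie in a strip of width $h=|v_1|$ whose boundary passes through $0$. Uniformly in its direction, such a strip contains $O((1+h)\varrho)$ lattice points of modulus at most $\varrho$, for $\varrho\ge1$. So $\sum|v|^{-2}$ is $O(\log(2+h))$ over the strip, and $O((1+h)/R)$ over its part $|v|>R$.

Split the sum according to whether $|v_1|\le\sqrt R$. If $k_1\ge3$, these bounds show that the series converges absolutely and that truncation changes it by $O(R^{-1/3})$, uniformly in $\theta$. There are $O(Q^2)$ pairs, so the total truncation error is $O(1/Q)$.

The finite product $\mathbb G_{\theta,R}$ changes at only finitely many directions, all of them rational. It therefore suffices to prove
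$$\sum_{\lambda\text{ primitive},\ |\lambda|>Q}\|\mathbb G_{\lambda^-,R}-\mathbb G_{\lambda^+,R}\|\ll Q^{-1/2}(\log R)^{2K+1}.\tag{3}$$

*Reduction to lines.* Both products factor over the lines $\ell=m\mu+\mathbb Z\lambda$ with $m\ge1$, in the same order, followed by a half-line. Every partial product is $O((\log R)^K)$. The two half-line factors differ by $O(|\lambda|^{-3})$, which sums to $O(1/Q)$.

On a line $\ell$, the two factors $T_\ell$ and $T'_\ell$ are products over the same points in opposite orders. By telescoping, it remains to show
$$\sum_{|\lambda|>Q}\ \sum_\ell\|T_\ell-T_\ell'\|\ll Q^{-1/2}\log R.$$
The coefficients of words of length at most one agree.

*Words of length at least three.* A line contains at most one point with $|v|<|\lambda|/2$, and the sum of $|v|^{-2}$ over its other points is $O(|\lambda|^{-2})$. So these coefficients are
$$O\Big(|\lambda|^{-4}\sum_{v\in\ell,\ |v|\le R}|v|^{-2}\Big).$$
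Their total is $O(Q^{-2}\log R)$.

*Words $z_kz_l$.* The coefficient in $T_\ell-T'_\ell$ is antisymmetric in $k$ and $l$, so we may assume $l\ge3$. Put $\phi(v)=v^{-k}$ for $0<|v|\le R$, and $\phi(v)=0$ otherwise. The coefficient is
$$\sum_{v\in\ell,\ |v|\le R}v^{-l}\sum_{n\ge1}\big(\phi(v+n\lambda)-\phi(v-n\lambda)\big).$$
The total over $\ell$ and $\lambda$ is therefore
$$\ll\sum_{v\ne0}|v|^{-3}\sum_{|u|>Q}|\phi(v+u)-\phi(v-u)|,$$
where $u$ and $v$ run over the lattice. The inner sum is always $O(\log R)$. So the terms with $|v|>\sqrt Q$ contribute $O(Q^{-1/2}\log R)$.

For $|v|\le\sqrt Q$, the inner sum is $O(|v|/Q)$. This is immediate if $k\ge3$. If $k=2$, use $(u+v)^{-2}-(u-v)^{-2}=O(|v||u|^{-3})$. In addition there are $O(|v|R)$ vectors $u$ for which exactly one of $v\pm u$ lies in the disc, and they contribute $O(|v|/R)$. So the terms with $|v|\le\sqrt Q$ total $O(Q^{-1}\log Q)$. This proves (3). ∎

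By Lemma 1,
$$\widetilde{\mathbb G}_{\lambda^-}=K_\lambda\widetilde{\mathbb G}_{\lambda^+},\qquad K_\lambda=e^{-\eta_\lambda t}J_\lambda e^{\eta_\lambda t}.$$
Since $\eta_\lambda$ is bounded, $K_\lambda=1+O(|\lambda|^{-3})$. Thus ordered products of the $K_\lambda$ converge absolutely and are uniformly bounded. Proposition 3 now gives, for every counterclockwise arc from $\theta$ to $\theta'$,
$$\widetilde{\mathbb G}_\theta=\Big(\prod_{\theta<\lambda<\theta'}K_\lambda\Big)\widetilde{\mathbb G}_{\theta'}.\tag{4}$$
Here the factors are written from left to right along the arc.

For a full turn, the product is an element $e^x$, with $x$ in the completion of $\mathfrak h\otimes\mathbb C$. It fixes a series with constant term 1. So the lowest-weight component of $x$ kills $1$, and $x=0$ by Lemma 2(i). Conjugating by $e^{G_2(\tau)t}$ proves (1).

## 4. Proof of Theorem A

**The action.** Let $I=\ker(G\colon\mathfrak H\to\mathcal E)$. By [BKan, Main Theorem B], $I$ is homogeneous, and $I_{\mathbb C}=I\otimes\mathbb C$ is the space of all complex linear relations among the coefficients of $\mathbb G(\tau,1)$. Since
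$$\mathbb G(\tau,-1)=[-1]\,\overline{\mathbb G(-\bar\tau,1)},$$
the coefficients of $\mathbb G(\tau,-1)$ have the same space of relations.

By Lemma 1, the transpose of $J_1$ therefore preserves $I_{\mathbb C}$. So does its logarithm. As $I$ is homogeneous, so does the transpose of each $s_a$. The transpose of $t$ preserves $I$ by [BKan, Main Theorem A]. Thus $\mathfrak h$ acts on $\mathcal E$, and it acts by derivations by Lemma 1.

**The invariants.** Let $f=G(w)\in\mathcal E_k$ be killed by $\mathfrak h$. By (4), all the $\mathbb G_\theta$ lie in the orbit of $\mathbb G(\tau,1)$ under the group of $\mathfrak h\otimes\mathbb C$. Hence $\langle w,\mathbb G_\theta\rangle$ does not depend on $\theta$.

If $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(c,d)$ and $\theta=(c\tau+d)^-$, this number is $(f|_k\gamma)(\tau)$. Since $f$ is also holomorphic at the cusp, it is a modular form.

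Conversely, the one-letter words $z_4$ and $z_6$ do not occur in the image of $t$ or of any $s_a$. So $G_4$ and $G_6$ are invariant. As $\mathcal E\otimes\mathbb C$ embeds in the holomorphic functions, we get $\mathcal E^{\mathfrak h}=\mathbb Q[G_4,G_6]$.

The ideal $\mathfrak g$ kills $G_2$ for weight reasons. On $\mathcal E^{\mathfrak g}$, the operator $t$ is a locally nilpotent derivation that sends $G_2$ to $1$. Hence $\mathcal E^{\mathfrak g}=\mathcal E^{\mathfrak h}[G_2]$.

**The splitting.** The prounipotent group $\mathcal G=\operatorname{Spec}U(\mathfrak g)^\vee$ acts on $Y=\operatorname{Spec}\mathcal E$, which gives the coaction. Choose a homogeneous basis $(x_i)$ of $\mathfrak g$. By Lemma 2(i), there are $w_i\in\mathfrak H$, of the same weights, with $\langle w_i,x_j(1)\rangle=\delta_{ij}$. Put $f_i=G(w_i)$.

For a point $y$ of $Y$ over any $\mathbb Q$-algebra, homogeneity gives
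$$f_i\Big(\exp\big(\textstyle\sum_jc_jx_j\big)y\Big)=c_i+\big(\text{a polynomial in }y\text{ and the }c_j\text{ of smaller weight}\big).$$
So exactly one element of $\mathcal G$ moves $y$ into $Z=\{f_i=0\text{ for all }i\}$. Thus $\mathcal G\times Z\to Y$ is an isomorphism. It follows that $\mathcal O(Z)\cong\mathcal E^{\mathfrak g}$ and $\mathcal E\cong U(\mathfrak g)^\vee\otimes\mathcal E^{\mathfrak g}$.

Restriction to the orbit of the point $1\in Z$ identifies $\mathcal E/(G_2,G_4,G_6)$ with $U(\mathfrak g)^\vee$. ∎

## 5. Proof of Theorem B

Let $\mathfrak f$ be the free complex Lie algebra on letters $x_a^{(m)}$ of weight $a+2m$, and write $x_a=x_a^{(0)}$. Let $\mathfrak r$ be the kernel of the map $x_a^{(m)}\mapsto s_a^{(m)}$. Define derivations of $\mathfrak f$ by
$$\delta x_a^{(m)}=x_a^{(m+1)},\qquad Dx_a^{(m)}=m(a+m-1)\,x_a^{(m-1)}.$$
Then $[D,\delta]$ is the weight operator, and $\delta\mathfrak r\subset\mathfrak r$.

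The proofs of [Ba, Theorem B and Proposition 5.3] use only the $\mathfrak{sl}_2$-relations, the derivation property and positivity of the weights. They give $\mathfrak f=\bigoplus_{m\ge0}\delta^m(\ker D)$. They also show that the projection $\operatorname{pr}$ onto $\ker D$ satisfies
$$\operatorname{pr}[x_a^{(n)},x_b]=(-1)^n\binom{k-2}{n}^{-1}[x_a,x_b]_n,\qquad k=a+b+2n.\tag{5}$$
In weight $k$, the operator $\delta D$ acts on the $m$-th summand by $m(k-m-1)$, which is nonzero for $m\ge1$. So $\operatorname{pr}$ is a polynomial in $\delta D$, and hence a linear combination of the operators $\delta^jD^j$.

**A family of relations.** For a nonzero lattice vector $\lambda=c\tau+d$, put
$$u_\lambda=-2\pi ic/\lambda,\qquad \xi(\lambda)=\sum_a\lambda^{-a}e^{u_\lambda\delta}x_a,\qquad\kappa_\lambda=2\sum_{j\ge1}\xi(j\lambda).$$
Let $P(\tau)=\log\prod\exp\kappa_\lambda$, with the product over primitive $\lambda$ ordered as in (1). The order does not depend on $\tau$, and convergence is locally uniform. By (1), each weight component $P_k(\tau)$ lies in $\mathfrak r$.

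Direct differentiation gives $D\xi(\lambda)=2\pi i\,\partial_\tau\xi(\lambda)$. Since $D$ and $\partial_\tau$ are derivations, $DP=2\pi i\,\partial_\tau P$. Hence all $D^jP_k(\tau)$ lie in $\mathfrak r$, and therefore
$$\operatorname{pr}P_k(\tau)\in\mathfrak r.\tag{6}$$

**The quadratic part.** For $\mu=c'\tau+d'$, put $N=N(\lambda,\mu)=c'd-d'c$. This is positive exactly when $\operatorname{Im}(\mu/\lambda)>0$. Since $\kappa_{-\lambda}=-\kappa_\lambda$, the Baker–Campbell–Hausdorff formula gives the two-letter part of $P$ as
$$\sum_{\substack{\lambda,\mu\text{ primitive}\\0\le\arg\lambda<\arg\mu<\pi}}[\kappa_\lambda,\kappa_\mu]=\sum_{N(\lambda,\mu)>0}[\xi(\lambda),\xi(\mu)].$$

Modulo $\delta\mathfrak f$, we may apply $e^{-u_\mu\delta}$ to each summand. We have $u_\lambda-u_\mu=2\pi iN/(\lambda\mu)$. So by (5), the two-letter part of $\operatorname{pr}P_k$ is
$$\sum_{a+b+2n=k}\frac{(-2\pi i)^n(k-2-n)!}{(k-2)!}\,E_{a,b,n}(\tau)\,[x_a,x_b]_n,\qquad E_{a,b,n}=\sum_{N(\lambda,\mu)>0}\frac{N^n}{\lambda^{a+n}\mu^{b+n}}.\tag{7}$$
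These sums converge absolutely, because $N\ll|\lambda||\mu|$.

For $2\le s\le k-2$, Cohen's kernel has the expansion [KZ, §1]
$$C_s:=\sum_{N(\lambda,\mu)=1}\mu^{-s}\lambda^{s-k}=\gamma_k(-i)^s\binom{k-2}{s-1}\sum_f\Lambda(f,k-s)\frac{f}{\langle f,f\rangle}.$$
Here $f$ runs over the normalized eigenforms in $S_k$, and $\gamma_k\ne0$ depends only on $k$.

Grouping terms by determinant gives $E_{a,b,n}=\sum_{N\ge1}N^{n+1-k}\,T_NC_{b+n}$, where $T_N$ is the Hecke operator. This multiplies the $f$-component of $C_{b+n}$ by $L(f,k-1-n)$. That Dirichlet series converges absolutely, since $n\le k/2-3$. Up to a nonzero constant depending only on $k$, (7) is therefore
$$\sum_f\frac{f(\tau)}{\langle f,f\rangle}\sum_{a+b+2n=k}(-1)^{n+\frac{b-1}2}\binom{k-2}{a+n-1}\Lambda(f,k-1-n)\,\Lambda(f,a+n)\,[x_a,x_b]_n .$$

**Separating the relations.** The eigenforms are linearly independent functions. So a linear combination of the relations (6), at finitely many points $\tau$, isolates a given $f$ in the two-letter part. All letters have odd weight and $k$ is even, so every other term has at least four letters.

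By Lemma 2(ii), $\mathfrak r$ is stable under $x_a^{(m)}\mapsto(-1)^mx_a^{(m)}$. The two eigencomponents of our relation under this involution are the required relations. ∎

## 6. Proof of Theorem C

Recall that $\Lambda(f,k-s)=(-1)^{k/2}\Lambda(f,s)$. For an eigenform, the Euler product gives $\Lambda(f,s)\ne0$ when $s>(k+1)/2$.

The algebra $U(\mathfrak h)\otimes\mathbb C$ is a quotient of $\mathbb C\langle t,x_3,x_5,\dots\rangle$. Order the words of each weight as follows. Shorter words are larger. Words of equal length are compared lexicographically, with $t>x_3>x_5>\cdots$. This order is multiplicative. So the quotient is spanned by the words that contain no leading word of a relation as a factor.

**Even relations.** For each $k$ with $S_k\neq0$, choose one eigenform $f$, and let $r_k$ be its relation with $\varepsilon=0$. After rescaling, the shortest part of $r_k$ is $\sum_{a+b=k}p_{ab}\,x_ax_b$, where
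$$p_{ab}=-p_{ba}=(-1)^{\frac{b+1}2}\binom{k-2}{a-1}\Lambda(f,a).\tag{8}$$
Both $p_{3,k-3}$ and $p_{5,k-5}$ are nonzero. So the leading word of $r_k$ is $x_3x_{k-3}$.

**Odd relations.** Divide the relations with $\varepsilon=1$ by $\Lambda(f,k-2)$, and extend linearly to all $f\in S_k$. These relations contain no words of length less than three. Their part of length three is
$$\sum_{a+b=k-2}q_{ab}[x_a,x_b]_1,\qquad q_{ab}=q_{ba}=(-1)^{\frac{b-1}2}\binom{k-2}{a}\Lambda(f,a+1).$$
The coefficient of $tx_ax_b$ is $b\,q_{ab}$.

Add $c\,t\,r_{k-2}$ to such a relation, taking $c=0$ if $S_{k-2}=0$. The coefficient of $tx_ax_b$ becomes $b\,q_{ab}+c\,p_{ab}$, where $p$ now belongs to weight $k-2$. We claim that if these coefficients vanish for all $b\ne3$, then $c=0$ and $f=0$.

For $a,b\neq3$, adding the equations for $(a,b)$ and $(b,a)$ gives $q_{ab}=0$, and then $c\,p_{ab}=0$. Taking $a=5$ gives $c=0$. Hence $q_{3,k-5}=0$ as well, and all $q_{ab}$ vanish. The odd period polynomial of $f$ is then a multiple of $X^{k-3}Y+XY^{k-3}$. By the three-term relation it vanishes at $X=Y$, so it is zero. By Eichler–Shimura, $f=0$. This proves the claim.

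The words $tx_ax_b$ with $b\ne3$ are the largest words of length three and weight $k$. So all leading words in this space of relations have that form. If $S_{k-2}\ne0$, one of them is $tx_3x_{k-5}$, and we discard it. Exactly $\dim S_k$ words remain.

**Counting.** We have chosen leading words of the forms $x_3x_b$ and $tx_ax_b$, always with $b\ne3$. None is a factor of another. No proper suffix of one is a prefix of one of them. The words avoiding such a set have generating series $1/(1-V(x)+W(x))$, where $V$ counts the letters and $W$ counts the chosen words [An].

Let $S(x)=\sum_k\dim S_k\,x^k=x^{12}/((1-x^4)(1-x^6))$. The weights with $S_k\ne0$ have generating series $(1-x^{12})S(x)$. So
$$V=x^2+\frac{x^3}{1-x^2},\qquad W=(2-x^{12})\,S(x).$$
By Theorem A, the Hilbert series of $\mathcal E$ is that of $U(\mathfrak h)$ divided by $(1-x^4)(1-x^6)$. Finally,
$$(1-x^4)(1-x^6)(1-V+W)=\Omega(x)-x^{24}.\qquad∎$$

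## 7. Proof of Theorem D

Let $\mathfrak{ls}_4$ be the space of depth-four solutions of the linearized double shuffle equations. Its elements are the Lie polynomials $h$ in $e_0,e_1$ of depth four whose part ending in $e_1$ is a Lie polynomial in $z_1,z_2,\dots$. We use the following facts from [Br3].

- We have $\mathbf e_p\in\mathfrak{ls}_4$.
- If an element of $\mathfrak g^{\mathfrak m}$ has depth at least four, its depth-four part lies in $\mathfrak{ls}_4$.
- The element $\sum p_{ab}\{\sigma_a,\sigma_b\}$ has depth at least four. This is the Ihara–Takao relation together with depth parity.
- As polynomials in $y_0,\dots,y_4$, the elements of $\mathfrak{ls}_4$ are invariant under simultaneous translation and under cyclic permutation.

Cyclic invariance also reconciles our convention with that of [Br3], which uses words beginning with $e_1$.

**Lemma 4.** *If $h\in\mathfrak{ls}_4$ has weight $k>4$ and $h_*=0$, then $h=0$.*

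*Proof.* The hypothesis says that $\partial_{y_0}\partial_{y_1}\partial_{y_2}\partial_{y_3}h$ vanishes at $y_4=0$. By translation invariance it vanishes identically. By cyclic invariance, every monomial of $h$ then involves at most three variables.

Write $(n_0,\dots,n_4)$ for the coefficient of $y_0^{n_0}\cdots y_4^{n_4}$. Shuffling with $z_1$, and with $e_1$, gives
$$(0,a,b,c,0)+(a,0,b,c,0)+(a,b,0,c,0)+(a,b,c,0,0)=0,$$
$$\sum_{i+j=a}(i,j,b,c,0)+\sum_{i+j=b}(a,i,j,c,0)+\sum_{i+j=c}(a,b,i,j,0)+(a,b,c,0,0)=0.$$

First let $a,b,c>0$. Put $\alpha=(a,b,c,0,0)$ and $\beta=(a,b,0,c,0)+(b,c,0,a,0)$. The equations read $2\alpha+\beta=0$ and $3\alpha+2\beta=0$, so $\alpha=\beta=0$. Thus $(a,b,0,c,0)$ changes sign under a cyclic shift of $a,b,c$. Shifting three times shows that it vanishes. Hence no monomial involves three variables.

Now let $a,b>0$ and $c=0$. The equations read
$$3(a,b,0,0,0)+(a,0,b,0,0)=0,\qquad 4(a,b,0,0,0)+2(a,0,b,0,0)=0.$$
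Hence no monomial involves two variables. So $h$ is a multiple of $\sum_iy_i^{k-4}$, and translation invariance gives $h=0$. ∎

Let $f$ be an eigenform, and normalize $p$ by (8). For odd $a,b\ge1$ with $a+b=k-4$, put $c_{ab}=p_{a+2,b+2}$.

Take the relation of Theorem B with $\varepsilon=0$. The part involving only the $s_a^{(0)}$ is $-\Lambda(f,k-1)\,s_\psi$, for an element $\psi$ of the form stated in Theorem D. This $\psi$ has depth at least four.

Apply the relation to $1\in F$. Each of $t$ and $s_a$ raises word length by at least one. So, modulo words of length at least five,
$$\psi_*=\frac{\Lambda(f,k-3)}{\Lambda(f,k-1)}\,\nu,\qquad\nu=\sum_{a,b\ge3}c_{ab}\,[s_a,s_b]_2(1).\tag{9}$$

**Computing $\nu$.** Put $\beta_a=\rho_{\sigma_a}(z_2)$ and $\beta_{ab}=\rho_{\sigma_a}(\beta_b)$. Then $s_a^{(1)}=\frac12L_{\beta_a}$ and $s_a^{(2)}=-\frac14L_{[z_2,\beta_a]}$. Use $c_{ab}=-c_{ba}$ and
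$$\binom{a+1}2+(a+1)(b+1)+\binom{b+1}2=\binom{k-2}2.$$
This gives
$$-4\nu=(k-2)(k-3)\sum c_{ab}\,\beta_a\beta_b+[z_2,\Gamma],\qquad\Gamma=\sum a(a+1)\,c_{ab}\,\beta_{ab}.\tag{10}$$

Identify $z_{k_1}\cdots z_{k_r}$ with $y_0^{k_1-1}\cdots y_{r-1}^{k_r-1}$. Setting $z_1=0$ means discarding the monomials in which a variable is missing.

The lowest-depth part of $\rho_{\sigma_a}$ replaces a block $e_0^m$ by $[\operatorname{ad}(e_0)^{a-1}e_1,\,e_0^m]$. In polynomial notation this is $(y_i-y_{i+1})^{a-1}(y_{i+1}^m-y_i^m)$. Put $u=y_0-y_1$, $v=y_1-y_2$ and $w=y_2-y_0$. The shortest parts of $\beta_a$ and $\beta_{ab}$ are then
$$\beta_a=-u^a,\qquad\beta_{ab}=v^{a-1}(u^b+w^b)-u^{a-1}(v^b+w^b).$$
The first expression is zero in $F$ if $a=1$, and the second is zero in $F$ if $a=1$ or $b=1$. So we may include those indices in the sums (10). The first sum becomes $p_1(y_0-y_1,\,y_2-y_3)$.

For the second sum, note that $\sum a(a+1)c_{ab}X^{a-1}Y^b=Y^{-1}\partial_X^2p(X,Y)$. Apply $(\partial_u-\partial_v)^2$ to the period relation $p(u,v)=p(u,w)-p(v,w)$, where $w=-u-v$. Together with antisymmetry, this gives
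$$\Gamma=-\Big(\frac{\partial_u^2}{v}+\frac{\partial_v^2}{u}+\frac{(\partial_u-\partial_v)^2}{w}\Big)p(u,v)=\frac{(u^2\partial_u^2+2uv\,\partial_u\partial_v+v^2\partial_v^2)\,p(u,v)}{uvw}.$$
By Euler's identity,
$$\Gamma=(k-2)(k-3)\,\frac{p(u,v)}{uvw}=(k-2)(k-3)\,p_0(y_0-y_1,\,y_2-y_1).$$

So the length-four part of $4\nu/((k-2)(k-3))$ is
$$-p_1(y_0-y_1,\,y_2-y_3)-y_0\,p_0(y_1-y_2,\,y_3-y_2)+y_3\,p_0(y_0-y_1,\,y_2-y_1).$$
Now set $y_4=0$ in the definition of $\mathbf e_p$, and discard the monomials missing one of $y_0,\dots,y_3$. Exactly these three terms remain. Hence this expression is $(\mathbf e_p)_*$.

**Conclusion.** By (9) and Lemma 4, the depth-four part of $\psi$ is
$$\frac{(k-2)(k-3)\,\Lambda(f,k-3)}{4\,\Lambda(f,k-1)}\;\mathbf e_p=\pi^2\,\frac{L(f,k-3)}{L(f,k-1)}\;\mathbf e_p .$$
The constant is nonzero. So $\mathbf e_p$ lies in the complexified depth-graded motivic Lie algebra.

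By Eichler–Shimura, the polynomials $p$ attached to eigenforms span all restricted even period polynomials. The map $p\mapsto\mathbf e_p$ and the depth-graded motivic Lie algebra are both defined over $\mathbb Q$. So every $\mathbf e_p$ with $p$ rational is motivic. ∎
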